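\documentclass[12pt,a4paper]{article}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{latexsym}
\newcommand{\proof}{\noindent{\it Proof: }}
\newcommand{\proofbox}{\mbox{ $\Box$}\\}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ovr}{\operatorname{ovr}}
\newcommand{\vr}{\operatorname{vr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dive}{\operatorname{div}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theo}[lemma]{Theorem}
\newtheorem{coro}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title{A volumetric Dvoretzky theorem and near-equality in the
Blaschke-Santal\'o inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every convex body in $\R^n$ is shown to have a section of dimension
$m\geq c(\varepsilon)n$ that fills at least a fraction
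$(1+\varepsilon)^{-m}$ of an ellipsoid containing it, and hence is almost
extremal in the Blaschke-Santal\'o inequality. The underlying estimate, an
average over the dimensions of the sections, is of optimal order.
\end{abstract}

\section{Introduction}

Our sources for convexity and for its high-dimensional aspects are
R.~Schneider \cite{Sch14} and S.~Artstein-Avidan, A.~Giannopoulos,
V.D.~Milman \cite{AGM15}. The Euclidean unit ball of $\R^n$ is $B^n$, its
volume is $\kappa_n$, and $\sigma$ is the uniform probability measure on
$S^{n-1}$. The volume $V(\cdot)$ of a convex set is measured in its affine
hull. For a convex body $K\subset\R^n$, let $K^z$ be its polar about an
interior point $z$, let $K^\circ=K^0$, and let
$$
{\cal P}(K)=\min_{z\in{\rm int}K}V(K)V(K^z)
$$
be its volume product. The volume ratio and the outer volume ratio of $K$ are
$$
\vr(K)=\min_{{\cal E}\subset K}\left(\frac{V(K)}{V({\cal E})}\right)^{\frac1n}
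\mbox{ \ and \ }
\ovr(K)=\min_{{\cal E}\supset K}\left(\frac{V({\cal E})}{V(K)}\right)^{\frac1n},
$$
where ${\cal E}$ runs through the ellipsoids. We have
\begin{equation}
\label{BS}
\ovr(K)^{-n}\,\kappa_n^2\leq {\cal P}(K)\leq\kappa_n^2 .
\end{equation}
The upper bound is the Blaschke-Santal\'o inequality \cite{San49}. The lower
bound holds because $K\subset{\cal E}$ implies ${\cal E}^z\subset K^z$.

Ellipsoids are the only maximizers of ${\cal P}$. The structure of almost
maximizers was studied by F.~Barthe, K.J.~B\"or\"oczky, M.~Fradelizi
\cite{BBF14} for the functional forms of the inequality, and recently by
K.J.~B\"or\"oczky, K.~Patsalos, C.~Saroglou \cite{BPS26}. These stability
results concern a fixed dimension and a deficit tending to zero. When $n$ is
large, the natural quantity is $({\cal P}(K)/\kappa_n^2)^{1/n}$, which lies
between a positive absolute constant and $1$ by the theorem of J.~Bourgain and
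V.D.~Milman \cite{BoM87}. We ask how common the bodies are for which it is
close to $1$. The answer is that every convex body has such a section of
proportional dimension.

Two classical results point in this direction. The theorem of A.~Dvoretzky
\cite{Dvo61}, in the form due to V.D.~Milman \cite{Mil71}, provides sections
that are within a factor $1+\varepsilon$ of an ellipsoid (see B.~Klartag,
S.~Moshe \cite{KlM26} for recent progress on the role of $\varepsilon$). The
cube shows that their dimension cannot exceed the order $\log n$ in general.
The second result reaches proportional dimension at the price of a constant
factor.

\medskip
\noindent{\bf Theorem} \cite{BoM87,Mil86} (see \cite[Theorem~8.6.1]{AGM15})
{\it For $\lambda\in(0,1)$ there is a $C(\lambda)$ such that every
$0$-symmetric convex body in $\R^n$ has a projection of dimension at least
$\lambda n$ with volume ratio at most $C(\lambda)$, and a section of dimension
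at least $\lambda n$ with outer volume ratio at most $C(\lambda)$.}
\medskip

Recent work around this statement is due to D.~Galicer, A.E.~Litvak,
M.~Merzbacher, D.~Pinasco \cite{GLMP22} and A.E.~Litvak \cite{Lit26}. To our
knowledge, it was not known that $C(\lambda)$ can be taken to tend to $1$ as
$\lambda\to0$. We prove this, and symmetry is not needed for sections. If the
centroid of $K\subset\R^n$ is the origin, put
$$
\omega_m(K)=\min\{\log\ovr(K\cap E):\,
E\mbox{ is a linear subspace of dimension }m\}.
$$

\begin{theo}
\label{main}
There are absolute constants $C,c>0$ with the following properties.
\begin{enumerate}
\item If $K$ is a convex body in $\R^n$ with centroid $0$, and
$1\leq k\leq n/16$, then
$$
\sum_{k\leq m\leq n/2}\frac{\omega_m(K)}m\leq C\left(\log\log\frac nk\right)^2.
$$
\item If $K=[-1,1]^n$ and $1\leq k\leq n/C$, then this sum is at least
$c\,(\log\log\frac nk)^2$.
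\end{enumerate}
\end{theo}

The weights $1/m$ add up to a quantity of order $\log(n/k)$. Therefore, if
$n/k$ is large, then $\omega_m(K)$ is small for most $m$ with respect to these
weights. In particular we obtain the following.

\begin{coro}
\label{proportional}
Let $\varepsilon\in(0,\frac12]$, and let $K$ be a convex body in $\R^n$ with
centroid $0$. There is a linear subspace $E$ of dimension
\begin{equation}
\label{dimension}
m\geq n\exp\left(-\frac C\varepsilon\,\log^2\frac1\varepsilon\right)
\end{equation}
such that
$$
\ovr(K\cap E)\leq1+\varepsilon
\mbox{ \ and \ }
{\cal P}(K\cap E)\geq(1+\varepsilon)^{-m}\kappa_m^2 .
$$
If $K$ is $0$-symmetric, then it also has an orthogonal projection whose
dimension satisfies (\ref{dimension}) and whose volume ratio is at most
$1+\varepsilon$.
\end{coro}

The functional inequalities of \cite{BBF14} are almost tight on the same
subspace. Indeed, let $K$ be $0$-symmetric, let $\varphi$ be the restriction of
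$\|\cdot\|_K^2/2$ to $E$, and let $\varphi^*$ be its Legendre transform in $E$.
For any profile $\varrho\geq0$, polar coordinates give
$$
\int_E\varrho(\varphi)\int_E\varrho(\varphi^*)
=\frac{{\cal P}(K\cap E)}{\kappa_m^2}\left(\int_E\varrho(|x|^2/2)\,dx\right)^2 .
$$

\begin{remark}
\label{limits}
For small $\varepsilon$ and large $n$, Proposition~\ref{polytope} below shows
that the cube has no section of dimension at least
$n\exp(-\frac c\varepsilon\log\frac1\varepsilon)$ with outer volume ratio at
most $1+\varepsilon$. So the exponent in (\ref{dimension}) is optimal up to one
factor $\log\frac1\varepsilon$.

We do not remove this factor, and our argument does not allow the dimension $m$
to be prescribed. Both would follow from the bound
$\omega_m(K)\leq C\log\log(n/m)/\log(n/m)$ for each single $m\leq n/16$, which
we expect to be true. The stability exponents of \cite{BBF14} are not improved
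here.
\end{remark}

We also give a global version, in which the dimension is kept and the body is
intersected with a bounded number of its rotations.

\begin{theo}
\label{global}
Let $K$ be a convex body in $\R^n$ with centroid $0$, and let $C\leq M\leq n$.
There exist $T\in{\rm GL}(n)$, $j\leq M$ and $U_1,\ldots,U_j\in{\rm O}(n)$ such
that
$$
\log\ovr\left(U_1TK\cap\ldots\cap U_jTK\right)
\leq C\,\frac{(\log\log M)^2}{\log M}.
$$
\end{theo}

The upper bounds rest on the moments of the radial function of $K$. The $m$th
moment controls the volume of a random $m$-dimensional section, and a higher
moment controls its circumradius. The latter idea is due to B.~Klartag and
R.~Vershynin \cite{KlV07}; see also J.~Mourtada \cite{Mou26}. Our observation
is that, in a regular position of G.~Pisier, these moments vary so slowly that
the two quantities must nearly agree at most scales.

Throughout, $C$ and $c$ stand for positive absolute constants whose values may
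change from line to line.

\section{Regular ellipsoids and the Steiner formula}

Let $N(K,L)$ be the least number of translates of $L$ that cover $K$. The
following theorem is from \cite{Pis89}. For the dependence on $\alpha$, see
also \cite[Theorem~1]{Vri23}.

\begin{theo}[Pisier]
\label{Pisier}
Let $\alpha\in[1,2)$. Every $0$-symmetric convex body in $\R^n$ has a linear
image $L$ such that, for some $t_0\leq C(2-\alpha)^{-1/2}$ and all $t\geq t_0$,
$$
\max\{N(L,tB^n),\,N(L^\circ,tB^n),\,N(B^n,tL)\}
\leq\exp\left(n\,(t_0/t)^\alpha\right).
$$
\end{theo}

Write $h_D$ for the support function of $D$. By Dudley's entropy bound (see
\cite{AGM15}), a $0$-symmetric convex body $D\subset rB^n$ satisfies
\begin{equation}
\label{Dudley}
\int_{S^{n-1}}h_D\,d\sigma\leq\frac C{\sqrt n}\int_0^r\sqrt{\log N(D,tB^n)}\,dt.
\end{equation}
V.D.~Milman and A.~Pajor \cite{MiP00} proved that if the centroid of $K$ is
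$0$, then
\begin{equation}
\label{MP}
V(K\cap-K)\geq2^{-n}V(K).
\end{equation}

Next let $Q$ be an $n$-dimensional polytope. Its quermassintegrals are defined
by $V(Q+tB^n)=\sum_{i=0}^n\binom niW_it^i$, so that $W_0=V(Q)$ and
$W_n=\kappa_n$. Let $N_F$ be the normal cone of $Q$ at a face $F$. For
$1\leq i\leq n$, we define a random pair $(x,u)$ {\it of level $i$} as follows.
A face $F$ of dimension $n-i$ is chosen with probability proportional to
$V(F)V(N_F\cap B^n)$. Then $x\in F$ and $u\in N_F\cap S^{n-1}$ are chosen
uniformly and independently. By the local Steiner formula, for a Borel set
$\Omega$ of pairs and $t>0$,
\begin{equation}
\label{Steiner}
V\big(\{x+ru:\,(x,u)\in\Omega,\ 0<r\leq t\}\big)
=\mathbb{P}(\Omega)\binom niW_i\,t^i .
\end{equation}
The law of $u$ is the normalized area measure $S_{n-i}(Q,\cdot)$, and
$\langle x,u\rangle=h_Q(u)$. Hence Minkowski's formula reads
\begin{equation}
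\label{Minkowski}
\E\langle x,u\rangle=W_{i-1}/W_i .
\end{equation}
For both formulas we refer to \cite[Chapters~4 and 5]{Sch14}.

\section{Proof of Theorem~\ref{main} (the upper bound)}

Let $L$ be a convex body in a Euclidean space of dimension $m$, with $0$ in its
interior and with radial function $\rho_L$. For $q>0$, set
$$
I_L(q)=\left(\int_{S^{m-1}}\rho_L^q\,d\sigma\right)^{\frac1q}.
$$
This is a continuous non-decreasing function of $q$, and
$I_L(m)^m=V(L)/\kappa_m$. We need two propositions. The first says that a body
is almost round in volume if two such moments nearly agree. The second bounds
the total variation of $\log I_L$.

\begin{prop}
\label{moments}
Let $L$ be a random convex body of dimension $m$ with $0$ in its interior. If
$A\geq2$ and $0<a\leq b$ satisfy
$$
\E\,I_L(m)^m\geq a^m\mbox{ \ and \ }\E\,I_L(Am)^{Am}\leq b^{Am},
$$
then the infimum of $\log\ovr(L)$ over all outcomes is at most
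$$
2\log\frac ba+\frac{2\log(2eA)}A .
$$
\end{prop}

\proof
Put $q=Am$ and $v=I_L(m)$. Let $x_0$ be a point of $L$ of maximal norm $R$, so
that $\ovr(L)\leq R/v$. For $t=1/(2A)$, the set $(1-t)x_0+tL$ is contained in
$L$, has volume $t^m\kappa_mv^m$, and consists of points of norm at least
$(1-2t)R$. Therefore
$$
I_L(q)^q=\frac q{m\kappa_m}\int_L|x|^{q-m}\,dx
\geq (2A)^{-m}\,v^m\left((1-\tfrac1A)R\right)^{q-m}.
$$
Let $\lambda$ be the infimum of $\ovr(L)$. Then $R\geq\lambda v$, and
$\E\,v^q\geq(\E\,v^m)^A\geq a^q$ by Jensen's inequality. Taking expectations
gives
$$
b^q\geq(2A)^{-m}\left((1-\tfrac1A)\lambda\right)^{q-m}a^q .
$$
Since $-\log(1-\frac1A)\leq\frac1{A-1}$, it follows that
$$
\log\lambda\leq\frac A{A-1}\log\frac ba+\frac{\log(2A)+1}{A-1},
$$
and $A\geq2$ yields the claim.
\proofbox

\begin{prop}
\label{slow}
Let $K$ be a convex body in $\R^n$ with centroid $0$, let $1\leq k\leq n/16$ be
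real, and let $s=\log(n/k)$. After a suitable linear transformation of $K$, we
have
$$
I_K(n)\leq Cs^2I_K(k).
$$
\end{prop}

\proof
Let $\alpha=2-\frac1s$. We may assume that $L=K\cap-K$ satisfies the conclusion
of Theorem~\ref{Pisier}, with $t_0\leq C\sqrt s$. From $N(L,t_0B^n)\leq e^n$
and (\ref{MP}) we get
\begin{equation}
\label{top}
I_K(n)\leq2I_L(n)\leq2e\,t_0 .
\end{equation}

Let $r=t_0e^{s/\alpha}$, so that
\begin{equation}
\label{cover}
N(r^{-1}B^n,L)=N(B^n,rL)\leq e^k,
\end{equation}
and let $D=L^\circ\cap rB^n$. For $t\leq t_0$ we have
$N(D,tB^n)\leq e^n(3t_0/t)^n$, so this range contributes at most $Ct_0$ to the
right side of (\ref{Dudley}). The range $t_0\leq t\leq r$ contributes at most
$$
Ct_0\int_1^{e^s}y^{-1+\frac1{2s}}\,dy\leq Cst_0 .
$$
By Markov's inequality, there is a $W\leq Cst_0$ such that $h_D\leq W$ on a
subset of $S^{n-1}$ of measure at least $\frac12$. Consequently
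$$
V(B^n\cap WD^\circ)\geq\kappa_n/2 .
$$

Now $D^\circ={\rm conv}(L\cup r^{-1}B^n)\subset L+r^{-1}B^n$. By (\ref{cover}),
the body $WD^\circ$ is covered by at most $e^k$ translates of $2WL$. Since $L$
is $0$-symmetric, the Brunn-Minkowski inequality shows that
$V(B^n\cap(y+2WL))$ is largest at $y=0$. Using $k\leq n$, we deduce
$$
\frac{e^{-k}}2\leq\frac{V(B^n\cap2WL)}{\kappa_n}
=\int_{S^{n-1}}\min\{1,2W\rho_L\}^n\,d\sigma\leq\big(2W I_L(k)\big)^k .
$$
Thus $I_K(k)\geq I_L(k)\geq(4eW)^{-1}$. Together with (\ref{top}), this gives
$I_K(n)/I_K(k)\leq Cst_0^2\leq Cs^2$.
\proofbox

We turn to the first part of Theorem~\ref{main}. Let $s=\log(n/k)$, and note
that $s>e$. As $\omega_m(K)$ is invariant under linear maps, we may assume that
$K$ is in the position given by Proposition~\ref{slow}. The non-decreasing
function $\psi=\log I_K$ then satisfies
\begin{equation}
\label{variation}
\psi(n)-\psi(k)\leq C\log s .
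\end{equation}
If $E$ is a uniformly distributed subspace of dimension $m$, then a uniform
unit vector of $E$ is uniform on $S^{n-1}$. Hence
$\E\,I_{K\cap E}(q)^q=I_K(q)^q$ for every $q>0$, and Proposition~\ref{moments}
yields
\begin{equation}
\label{single}
\omega_m(K)\leq2\big(\psi(Am)-\psi(m)\big)+\frac{2\log(2eA)}A
\mbox{ \ for any $A\geq2$}.
\end{equation}
For each $q$, the sum of $1/m$ over the positive integers $m\in[q/A,q]$ is at
most $1+\log A$. Therefore
\begin{eqnarray}
\nonumber
\sum_{k\leq m\leq n/A}\frac{\psi(Am)-\psi(m)}m
&\leq&\int_k^n\Bigg(\sum_{q/A\leq m\leq q}\frac1m\Bigg)\,d\psi(q)\\
\label{telescope}
&\leq& C(1+\log A)\log s .
\end{eqnarray}

Let $A_0=\lceil s\rceil$, and observe that $k\leq n/A_0$. Applying
(\ref{single}) and (\ref{telescope}) with $A=A_0$, we obtain
$$
\sum_{k\leq m\leq n/A_0}\frac{\omega_m(K)}m
\leq C\log^2s+\frac{2\log(2eA_0)}{A_0}\,(1+s)\leq C\log^2s .
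$$
Applying them with $A=2$, we obtain
$$
\sum_{n/A_0<m\leq n/2}\frac{\omega_m(K)}m
\leq C\log s+\log(4e)\,(1+\log A_0)\leq C\log s .
$$
Adding the two estimates proves the first part of Theorem~\ref{main}.

\bigskip
To deduce Corollary~\ref{proportional}, let
$s=C_1\varepsilon^{-1}\log^2(1/\varepsilon)$ for a large absolute constant
$C_1$, and let $k=ne^{-s}$. If $k<1$, any line will do. Otherwise
$$
\sum_{k\leq m\leq n/2}\frac1m\geq s-\log4\geq\frac s2,
$$
so some $m\geq k$ satisfies
$\omega_m(K)\leq2Cs^{-1}\log^2s\leq\log(1+\varepsilon)$. The bound on the
volume product follows from (\ref{BS}).

If $K$ is $0$-symmetric, we apply this to $K^\circ$. We obtain a section
$L=K^\circ\cap E$ and a $0$-symmetric ellipsoid ${\cal E}\supset L$ in $E$ with
$V({\cal E})\leq(1+\varepsilon)^mV(L)$. Taking polars inside $E$, the
projection of $K$ onto $E$ is $L^\circ$, and it contains ${\cal E}^\circ$. By
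the Blaschke-Santal\'o inequality,
$$
V(L^\circ)\leq\kappa_m^2/V(L)\leq(1+\varepsilon)^m\,V({\cal E}^\circ),
$$
which completes the proof of Corollary~\ref{proportional}.

\section{Proof of Theorem~\ref{main} (the cube)}

Sections of the cube have few facets, and we show that a polytope with few
facets cannot fill much of a ball containing it. Related questions on the
volume product of polytopes are treated in \cite{AFZ19,HoK18}. The logarithmic
factor in Proposition~\ref{polytope} is akin to the covering bound of
H.S.M.~Coxeter, L.~Few and C.A.~Rogers \cite{CFR59}.

We first prove that if a simplicial cone is narrow, then a typical point of it
is close to the span of few of its generators. The choice of these generators
is the volume sampling of \cite{DRVW06}, in the regularized form of
\cite{DKM20}.

\begin{prop}
\label{cone}
Let $u_1,\ldots,u_i$ be a basis of $\R^i$, and let $G$ be a standard Gaussian
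vector conditioned to lie in the positive hull of this basis. For any
$\beta\geq1$ there is a random set $J\subset\{1,\ldots,i\}$, depending on $G$,
such that
$$
\E\,\dist\big(G,{\rm lin}\{u_j:\,j\in J\}\big)^2\leq\frac i\beta
\mbox{ \ and \ }
\E\,|J|\leq5\beta\,\E|G-w|^2\mbox{ \ for all $w\in\R^i$}.
$$
\end{prop}

\proof
Write $G=\sum_ja_j$, where $a_j=\lambda_ju_j$ and $\lambda_j>0$. Define
$$
H=\sum_ja_j\otimes a_j,\qquad R=({\rm Id}+H)^{-1},\qquad P=HR .
$$
We claim that
\begin{equation}
\label{effective}
\E\tr P\leq5\,\E|G-w|^2 .
\end{equation}

Fix a unit vector $e$, and consider the vector field $\zeta=Pe$ on the cone.
Its coordinates in the basis $(u_j)$ are
$\zeta^j=\lambda_j^2\langle u_j,Re\rangle$. Both $\zeta$ and
$\partial_\zeta\zeta$ are tangent to the boundary of the cone, because their
$j$th coordinates vanish when $\lambda_j=0$. All derivatives of $\zeta$ have
polynomial growth. With the notation
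$\delta\zeta=\langle G,\zeta\rangle-\dive\zeta$, integration by parts therefore
gives $\E[f\,\delta\zeta]=\E\,\partial_\zeta f$ for smooth functions $f$ of
polynomial growth, and also $\E\,\delta(\partial_\zeta\zeta)=0$. Since
$$
\partial_\zeta(\delta\zeta)=|\zeta|^2+\delta(\partial_\zeta\zeta)
+\tr\big((\nabla\zeta)^2\big),
$$
the choice $f=\delta\zeta$ leads to
\begin{equation}
\label{Bochner}
\E(\delta\zeta)^2=\E|\zeta|^2+\E\tr\big((\nabla\zeta)^2\big).
\end{equation}

Put $b_j=\langle a_j,Re\rangle$ and
$D_{jl}=\delta_{jl}-\langle a_j,Ra_l\rangle$. The matrix $D$ equals
$({\rm Id}+\Gamma)^{-1}$, where $\Gamma$ is the Gram matrix of
$a_1,\ldots,a_i$. In particular $D$ is symmetric and $\sum_lD_{jl}^2\leq1$.
From $\partial R/\partial\lambda_l=-2\lambda_l\,R(u_l\otimes u_l)R$ we get
$$
\frac{\partial\zeta^j}{\partial\lambda_l}=2\,\frac{\lambda_j}{\lambda_l}\,D_{jl}\,b_l .
$$
It follows that
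$$
\tr\big((\nabla\zeta)^2\big)=4\sum_{j,l}D_{jl}^2\,b_jb_l\leq4\sum_jb_j^2
=4\langle e,RHRe\rangle\leq4\langle e,Pe\rangle .
$$
In addition $|\zeta|^2\leq\langle e,Pe\rangle$, so (\ref{Bochner}) yields
$\E(\delta\zeta)^2\leq5\,\E\langle e,Pe\rangle$. Choosing
$f=\langle G-w,e\rangle$, we have
$$
\E\langle e,Pe\rangle=\E[f\,\delta\zeta]
\leq\big(\E f^2\big)^{\frac12}\big(5\,\E\langle e,Pe\rangle\big)^{\frac12}.
$$
Thus $\E\langle e,Pe\rangle\leq5\,\E\langle G-w,e\rangle^2$, and summing over
an orthonormal basis proves (\ref{effective}).

Let $\Gamma_J$ be the principal submatrix of $\Gamma$ indexed by $J$. By the
Cauchy-Binet formula,
$\det({\rm Id}+\beta H)=\sum_J\beta^{|J|}\det\Gamma_J$. Given $G$, we choose
$J$ with probability proportional to $\beta^{|J|}\det\Gamma_J$. Differentiating
in $\beta$ shows that
$$
\E\big[\,|J|\,\big|\,G\big]=\tr\big(\beta H({\rm Id}+\beta H)^{-1}\big)\leq\beta\tr P,
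$$
which together with (\ref{effective}) gives the bound on $\E|J|$.

Let $d_J$ be the distance of $G$ from ${\rm lin}\{u_j:\,j\in J\}$. The same
expansion with the additional vector $G$ gives
$$
\det({\rm Id}+\beta H+G\otimes G)=\sum_J\beta^{|J|}\det\Gamma_J\,(1+d_J^2).
$$
Dividing by $\det({\rm Id}+\beta H)$, we find that
$$
\E\big[d_J^2\,\big|\,G\big]=\langle G,({\rm Id}+\beta H)^{-1}G\rangle
\leq\beta^{-1}\langle G,H^{-1}G\rangle=i/\beta ,
$$
where the last equality uses that $G$ is the sum of the basis
$a_1,\ldots,a_i$.
\proofbox

\begin{prop}
\label{polytope}
If $C\leq s\leq cn$, and an $n$-dimensional polytope $Q$ has at most $ne^s$
facets, then
$$
\log\ovr(Q)\geq c\,\frac{\log s}s .
$$
\end{prop}

\proof
The hypothesis allows us to treat $n$, $s$ and $n/s$ as large. Let
$\varepsilon=\log\ovr(Q)$. We may assume that $\varepsilon\leq\frac14$, that
$Q\subset B^n$, and that $V(Q)=e^{-\varepsilon n}\kappa_n$. For the random pair
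$(x,u)$ of level $i$, let
$$
\theta_i=1-\E\langle x,u\rangle\geq0 .
$$
By (\ref{Minkowski}), we have $W_i\geq W_0\geq e^{-n/4}\kappa_n$ for every $i$,
and
\begin{equation}
\label{sumtheta}
\varepsilon n=\log\frac{W_n}{W_0}=-\sum_{i=1}^n\log(1-\theta_i)\geq\sum_{i=1}^n\theta_i .
\end{equation}
Let $\beta=2^{10}$. We claim that
\begin{equation}
\label{thetaclaim}
\theta_i\geq\frac1{1620\,\beta}\cdot\frac n{is}
\mbox{ \ \ for $n/s\leq i\leq n-1$}.
\end{equation}
In proving this, we may assume that $\theta_i\leq2^{-10}$.

Let $\chi$ be independent of $(x,u)$ and distributed as the length of a
standard Gaussian vector in $\R^i$, and let $G=\chi u$. Using $|x|\leq1$ and
$\sqrt i\,\E\chi\geq i-1$, we obtain
$$
\E|G-\sqrt i\,x|^2\leq2i-2(i-1)(1-\theta_i)\leq2(1+i\theta_i).
$$
We subdivide each normal cone $N_F$ into simplicial cones generated by facet
normals of $Q$. Conditionally on $F$, on $x$, and on the simplicial cone
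containing $u$, the vector $G$ is as in Proposition~\ref{cone}. We apply that
proposition with $w$ equal to the projection of $\sqrt i\,x$ onto
${\rm lin}\,N_F$. It gives a random set $J$ of facet normals, spanning a
subspace $S$, such that
$$
\E|J|\leq10\beta(1+i\theta_i)\mbox{ \ and \ }\E\,\dist(G,S)^2\leq i/\beta .
$$

Put $m=\lceil80\beta(1+i\theta_i)\rceil$. Each of the four events
$$
|J|>m,\qquad\dist(G,S)^2>\frac i{128},\qquad\chi^2<\frac i2,\qquad|u-x|>\frac18
$$
has probability at most $\frac18$. For the first two this is Markov's
inequality. For the third it is Chebyshev's inequality, as $i\geq64$. For the
last it follows from $\E|u-x|^2\leq2\theta_i$. Let $\Omega$ be the set of pairs
$(x,u)$ for which some subspace $S$ spanned by at most $m$ facet normals
satisfies $\dist(u,S)\leq\frac18$ and $\dist(x,S)\leq\frac14$. We have shown
that $\mathbb{P}(\Omega)\geq\frac12$.

Suppose that $m\leq n/8$. If $S$ has dimension $l\leq m$, then the set
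$$
Z_S=\{y\in B^n:\,\dist(y,S)\leq\tfrac14\}
$$
has volume at most $\kappa_l\kappa_{n-l}4^{-(n-l)}$. This is at most
$2^{-5n/4}\kappa_n$, because $B^l\times B^{n-l}\subset\sqrt2\,B^n$. There are
at most $(ne^{s+1}/m)^m$ subspaces $S$ to consider. For $(x,u)\in\Omega$ and
$0<r\leq t$, the point $x+ru$ lies in one of the sets $(1+t)Z_S$. Therefore
(\ref{Steiner}) yields
$$
\frac12\binom ni\,t^i\,e^{-n/4}\leq
\left(\frac{ne^{s+1}}m\right)^m2^{-5n/4}(1+t)^n .
$$
For $t=i/(n-i)$, we have $\binom nit^i\geq(1+t)^n/(n+1)$. Since $n$ is large,
we deduce that $\mu=m/n$ satisfies
$$
\mu\left(s+1+\log\frac1\mu\right)\geq\frac54\log2-\frac14-\frac{\log(2n+2)}n\geq\frac12 .
$$
Here $\mu(1+\log\frac1\mu)<0.4$, as $\mu\leq\frac18$, and hence $m\geq n/(10s)$.
This last inequality is also true if $m>n/8$.

It follows that $1+i\theta_i\geq n/(810\,\beta s)$, which implies
(\ref{thetaclaim}) because $n/s$ is large. Substituting (\ref{thetaclaim}) into
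(\ref{sumtheta}) gives $\varepsilon\geq c\,s^{-1}\log(s/2)$, as required.
\proofbox

Now let $K=[-1,1]^n$. An $m$-dimensional section of $K$ has at most
$2n=me^{s_m}$ facets, where $s_m=\log(2n/m)$. Let $k'=\max\{k,\sqrt n\}$, and
let $C_2$ be a sufficiently large absolute constant. If $n/k$ is large, then
Proposition~\ref{polytope} applies whenever $k'\leq m\leq n/C_2$. Comparing the
sum with $\int y^{-1}\log y\,dy$, we obtain
$$
\sum_{k\leq m\leq n/2}\frac{\omega_m(K)}m
\geq c\sum_{k'\leq m\leq n/C_2}\frac{\log s_m}{m\,s_m}
\geq c\left(\log\log\frac n{k'}\right)^2 .
$$
Since $\log(n/k')\geq\frac12\log(n/k)$, this proves the second part of
Theorem~\ref{main}.

Finally, a section of the cube of dimension $m\geq k$ has at most $me^s$ facets
for $s=\log(2n/k)$. Applying Proposition~\ref{polytope} with this $s$ gives the
statement about the cube in Remark~\ref{limits}.

\section{Proof of Theorem~\ref{global}}

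Let $k=n/(2\sqrt M)$. We put $K$ in the position given by
Proposition~\ref{slow}, so that
$$
\log\frac{I_K(n)}{I_K(k)}\leq C\log\log M .
$$
Let $A=\lceil\log M\rceil$, let $l_0$ be the largest integer with
$(2A)^{l_0}\leq\sqrt M$, and let $p_l=n/(2A)^l$. Then
$l_0\geq c\log M/\log\log M$. For $l=1,\ldots,l_0$, the intervals
$[p_l/2,Ap_l]=[p_l/2,p_{l-1}/2]$ lie in $[k,n]$ and do not overlap. Hence there
is an $l$ such that $p=p_l$ satisfies
\begin{equation}
\label{plateau}
\log\frac{I_K(Ap)}{I_K(p/2)}\leq C\,\frac{(\log\log M)^2}{\log M}.
\end{equation}
Note that $j=n/p$ is an integer, that $j\leq\sqrt M$, and that $p\geq\sqrt M$.

Let $L=U_1K\cap\ldots\cap U_jK$, where the $U_i\in{\rm O}(n)$ are independent
and uniformly distributed. For a fixed unit vector $u$, the value $\rho_L(u)$
is the minimum of $j$ independent copies of $\rho_K(v)$, where $v$ is uniform
on $S^{n-1}$. Bounding the minimum by the geometric mean, we get
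$$
\E\,I_L(An)^{An}\leq I_K(Ap)^{An}.
$$
On the other hand, define $a>0$ by
$a^p=\sup_{r>0}r^p\,\sigma(\{\rho_K\geq r\})$. Then
$$
\E\,I_L(n)^n\geq\sup_{r>0}r^n\,\sigma(\{\rho_K\geq r\})^j=a^n .
$$
We have $a\leq I_K(p)\leq I_K(Ap)$ by Markov's inequality. Moreover
$$
I_K(p/2)^{p/2}\leq\int_0^\infty\frac p2\,r^{\frac p2-1}\min\{1,(a/r)^p\}\,dr=2a^{p/2},
$$
and thus $a\geq2^{-2/p}I_K(p/2)$. By Proposition~\ref{moments}, the infimum of
$\log\ovr(L)$ over $U_1,\ldots,U_j$ is at most
$$
2\log\frac{I_K(Ap)}{I_K(p/2)}+\frac{4\log2}p+\frac{2\log(2eA)}A .
$$
In view of (\ref{plateau}) and the choice of $A$, Theorem~\ref{global} follows.

\begin{thebibliography}{99}

\bibitem{AFZ19}
M. Alexander, M. Fradelizi, A. Zvavitch:
Polytopes of maximal volume product.
Discrete Comput. Geom., 62 (2019), 583--600.

\bibitem{AGM15}
S. Artstein-Avidan, A. Giannopoulos, V.D. Milman:
Asymptotic geometric analysis, Part I.
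Amer. Math. Soc., Providence, 2015.

\bibitem{BBF14}
F. Barthe, K.J. B\"or\"oczky, M. Fradelizi:
Stability of the functional forms of the Blaschke-Santal\'o inequality.
Monatsh. Math., 173 (2014), 135--159.

\bibitem{BPS26}
K.J. B\"or\"oczky, K. Patsalos, C. Saroglou:
On Ball's conjectured Santal\'o type inequality.
arXiv:2602.20325.

\bibitem{BoM87}
J. Bourgain, V.D. Milman:
New volume ratio properties for convex symmetric bodies in $\R^n$.
Invent. Math., 88 (1987), 319--340.

\bibitem{CFR59}
H.S.M. Coxeter, L. Few, C.A. Rogers:
Covering space with equal spheres.
Mathematika, 6 (1959), 147--157.

\bibitem{DKM20}
M. Derezi\'nski, R. Khanna, M.W. Mahoney:
Improved guarantees and a multiple-descent curve for column subset selection
and the Nystr\"om method.
Adv. Neural Inf. Process. Syst., 33 (2020).

\bibitem{DRVW06}
A. Deshpande, L. Rademacher, S. Vempala, G. Wang:
Matrix approximation and projective clustering via volume sampling.
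Theory Comput., 2 (2006), 225--247.

\bibitem{Dvo61}
A. Dvoretzky:
Some results on convex bodies and Banach spaces.
Proc. Internat. Sympos. Linear Spaces, Jerusalem, 1961, 123--160.

\bibitem{GLMP22}
D. Galicer, A.E. Litvak, M. Merzbacher, D. Pinasco:
On the volume ratio of projections of convex bodies.
arXiv:2211.06094.

\bibitem{HoK18}
S. Hoehner, G. Kur:
A concentration inequality for random polytopes, Dirichlet-Voronoi tiling
numbers and the geometric balls and bins problem.
arXiv:1801.00167.

\bibitem{KlM26}
B. Klartag, S. Moshe:
A polynomial bound in Dvoretzky's theorem.
arXiv:2610.03204.

\bibitem{KlV07}
B. Klartag, R. Vershynin:
Small ball probability and Dvoretzky's theorem.
Israel J. Math., 157 (2007), 193--207.

\bibitem{Lit26}
A.E. Litvak:
A remark on projection outer volume ratio.
arXiv:2610.09562.

\bibitem{Mil71}
V.D. Milman:
A new proof of A. Dvoretzky's theorem on cross-sections of convex bodies.
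Funkcional. Anal. i Prilo\v zen., 5 (1971), no. 4, 28--37.

\bibitem{Mil86}
V.D. Milman:
In\'egalit\'e de Brunn-Minkowski inverse et applications \`a la th\'eorie
locale des espaces norm\'es.
C. R. Acad. Sci. Paris, 302 (1986), 25--28.

\bibitem{MiP00}
V.D. Milman, A. Pajor:
Entropy and asymptotic geometry of non-symmetric convex bodies.
Adv. Math., 152 (2000), 314--335.

\bibitem{Mou26}
J. Mourtada:
Quantitative characterization of Gaussian small ball probabilities.
arXiv:2611.17071.

\bibitem{Pis89}
G. Pisier:
A new approach to several results of V. Milman.
J. Reine Angew. Math., 393 (1989), 115--131.

\bibitem{San49}
L.A. Santal\'o:
Un invariante af\'{\i}n para los cuerpos convexos del espacio de $n$
dimensiones.
Portugaliae Math., 8 (1949), 155--161.

\bibitem{Sch14}
R. Schneider:
Convex bodies: the Brunn-Minkowski theory. Second edition.
Cambridge University Press, 2014.

\bibitem{Vri23}
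B.-H. Vritsiou:
Regular ellipsoids and a Blaschke-Santal\'o-type inequality for projections of
non-symmetric convex bodies.
arXiv:2303.17753.

\end{thebibliography}
\end{document}
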